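\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fS}{\mathfrak S}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Prime values of cubic polynomials at quadratic integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No cubic polynomial in one variable is known to take infinitely many prime values at the integers. We show that every irreducible cubic does so at the real quadratic integers. More generally, we prove the Bateman--Horn formula for every irreducible cubic polynomial in two variables whose zero locus is a triangle, such as $x^3+2y^3-6xy+4$.
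\end{abstract}

\maketitle

\section{Introduction}

Bunyakovsky conjectured that an irreducible polynomial $f\in\Z[t]$ with no fixed prime divisor is prime, up to sign, at infinitely many integers. No case of degree greater than one has been proved, and $t^3+2$ is a well known example.

More is known in two variables. Iwaniec \cite{Iw} treated the quadratic polynomials which depend essentially on both variables. In higher degree the values usually form a sparse set. Friedlander and Iwaniec \cite{FI} overcame this difficulty for $x^2+y^4$, and Heath-Brown \cite{HB} did so for $x^3+2y^3$. Heath-Brown and Moroz extended the latter result to binary cubic forms \cite{HBM1} and to their translates \cite{HBM2}. Maynard \cite{Ma} obtained analogous theorems for incomplete norm forms of higher degree in more variables.

The cubic polynomials in these works factor over a number field. Suppose that a cubic $F(x,y)$ is irreducible over $\Q$ but not over $\mathbb C$. Its zero locus then consists of three conjugate lines, and there are three possibilities. If the lines are parallel, then $F$ is a polynomial in one variable in disguise, and we face Bunyakovsky's problem. If they are concurrent, then $F$ is a translate of a binary form, which is the case of Heath-Brown and Moroz. In the remaining case, which is the generic one, the lines form a triangle. We know of no polynomial of this kind which has been shown to represent infinitely many primes. We prove the formula predicted by the heuristic of Bateman and Horn \cite{BH} for all of them.

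\begin{thm}\label{thm:1}
Let $F$ be a cubic polynomial, irreducible in $\Z[x,y]$, whose complex zero locus consists of three lines forming a triangle. Let $\rho(p)$ be the number of solutions of $F(x,y)\equiv0\bmod p$. Then, as $X\to\infty$,
\[
\#\{1\le x,y\le X: |F(x,y)|\textup{ is prime}\}=(\fS+o(1))\frac{X^2}{3\log X},
\qquad \fS=\prod_p\frac{1-\rho(p)/p^2}{1-1/p}.
\]
The product converges, and it is positive unless $F$ has a fixed prime divisor.
\end{thm}

Together with \cite{HBM2}, this settles the infinitude of prime values for all cubics which depend essentially on two variables and are not absolutely irreducible. It also shows that the cubic case of Bunyakovsky's conjecture becomes true if the argument may be an algebraic integer of degree two.

\begin{thm}\label{thm:2}
Let $f$ be a cubic polynomial, irreducible in $\Z[t]$. There are infinitely many real quadratic integers $\vartheta$ such that the norm of $f(\vartheta)$ is prime, up to sign. The number of such $\vartheta$ with trace and norm in $[1,X]$ is asymptotic to $c_fX^2/\log X$ for some $c_f>0$.
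\end{thm}

For instance, if $\vartheta$ has norm $x$ and trace $y$, then $\vartheta^3+2$ has norm $x^3+2y^3-6xy+4$.

The proof combines Type I and Type II estimates by means of Harman's sieve \cite{Har}. As in \cite{HB}, we factor over a cubic field. The Type II sums then run over pairs $\alpha,\beta\in\Z^3$ with $\alpha\cdot\beta=h$, and Cauchy--Schwarz leads to two equations $\alpha\cdot\beta=\alpha\cdot\beta'=h$. For concurrent lines one has $h=0$. Then $\alpha$ is proportional to $\beta\times\beta'$, and Heath-Brown's argument rests on this fact. For a triangle one has $h\ne0$, and the existence of $\alpha$ depends on the size of a modular inverse.

We deal with this in two steps. First, Weil's bound gives a small power saving in the resulting sums of Kloosterman fractions. This is enough only when $\alpha$ is nearly as long as the diagonal terms allow. Second, we cut the range for $\beta$ into narrow cones and change basis in each cone. This turns every Type II sum into sums of that extreme shape, so that the small saving suffices in the whole range.

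\section{Notation and outline of the proof}\label{sec:outline}

Let $K$ be the field of definition of one of the three lines, and let $\mathcal O_K$ be its ring of integers. There are $\omega_0,\omega_1,\omega_2\in\mathcal O_K$ such that $F$ is a rational multiple of $N(\omega_0+x\omega_1+y\omega_2)$. Since the lines form a triangle, the $\omega_i$ are a basis of $K$ over $\Q$. If $\fd$ is the ideal they generate, then Gauss's lemma gives
\[
F(x,y)=\pm N(\omega_0+x\omega_1+y\omega_2)/N\fd .
\]
We write elements of $K\otimes\R$ as $\xi=z\omega_0+x\omega_1+y\omega_2$, and we put
\[
L=\Z\omega_0+\Z\omega_1+\Z\omega_2,\qquad h=[\fd:L],\qquad \ell(\xi)=hz .
\]
Thus $h\fd\subset L$, the linear form $\ell$ is integral on $\fd$, and our task is to count $\xi\in L$ with $\ell(\xi)=h$.

Let $\rho_K(p)$ be the number of prime ideals of norm $p$. For large $p$, exactly $\rho_K(p)$ of the three lines modulo $p$ are defined over $\mathbb F_p$, so
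\begin{equation}\label{eqn:rho}
\rho(p)=\rho_K(p)p+O(1).
\end{equation}
The assertions about $\fS$ follow from this and the Prime Ideal Theorem.

We use $\tau$, $\mu$, $\phi_K$ and $*$ for the divisor function, the M\"obius function, Euler's function and convolution on integral ideals. We write $e(\theta)=e^{2\pi i\theta}$ and $\cL=\log X$, and $c_q$ denotes the Ramanujan sum. We fix $0<\epsilon<1/100$ and take $X$ to be large. Implied constants may depend on $F$, on the fixed smooth functions and, unless stated otherwise, on $\epsilon$.

Fix a smooth function $W\ge0$ on $\R^2$, with compact support disjoint from the real lines on which $N(x\omega_1+y\omega_2)=0$, and let $W_0=\int W$. Fix a smooth $\psi\ge0$ supported on $[1,2]$ with $\int\psi=1$. Set
\[
Q=\cL^{C_0},\qquad H=XQ^{-12},
\]
where $C_0\ge4$ is an absolute constant chosen in \S\ref{sec:initial}. For $1\le k\le2H$ let
\[
a_k(\fn)=\sum_{\substack{\xi\in L,\ \ell(\xi)=k\\ \xi\fd^{-1}=\fn}}W\Big(\frac xX,\frac yX\Big).
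\]
Every $\xi$ counted here has all its conjugates of size $\asymp X$. Hence $a_k(\fn)\ll1$, and $a_k$ is supported on $N\fn\asymp X^3$.

We compare the condition $k=h$ with its major arc approximation
\[
m_Y(k)=\frac1Y\psi\Big(\frac kY\Big)\sum_{q\le Q}c_q(k-h),
\]
and we write $\kappa_Y(k)=\one_{k=h}-m_Y(k)$ for the difference. Note that
\begin{equation}\label{eqn:mtrivial}
m_Y(k)\ll Q^2/Y,\qquad \|\kappa_Y\|_1:=\sum_k|\kappa_Y(k)|\ll Q^2 .
\end{equation}
Models of this kind come from the circle method. They are used in a similar way in the work of Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} on $n^2+h$. Our sequences $\A=(a(\fn))$ and $\B=(b(\fn))$ are
\[
a=a_h,\qquad b=\sum_km_H(k)a_k .
\]
We have the following Type I and Type II estimates.

\begin{prop}\label{prop:I}
We have
\[
\sum_{N\fa\le X^{5/4}}\Big|\sum_{\fa\mid\fn}(a-b)(\fn)\Big|\ll X^2\cL^{-3}.
\]
\end{prop}

\begin{prop}\label{prop:II}
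Suppose that $u,v\ll\tau$ are both supported on ideals of norm greater than $X^{1+\epsilon}$. Then
\[
\sum_{\fa,\fb}u(\fa)v(\fb)\,(a-b)(\fa\fb)\ll X^2\cL^{-3}.
\]
\end{prop}

Let $\varpi$ be the indicator function of the prime ideals. Let $\varpi_0$ be its restriction to $X^{1-3\epsilon}\le N\fp\le X^{1+\epsilon}$, and $\varpi_1$ its restriction to $N\fp>X^{1+\epsilon}$. Let $S$ be the indicator function of the ideals with no prime factor of norm below $X^{1-3\epsilon}$.

Suppose that $N\fn\asymp X^3$. If $S(\fn)=1$, then $\fn$ has at most three prime factors. If one or two of the prime factors of $\fn$ are counted by $\varpi_0$, then their cofactor has norm $\gg X^{1-2\epsilon}$. It follows that, at $\fn$,
\begin{equation}\label{eqn:identity}
\varpi=S-\tfrac12\varpi_1*\varpi_1-\tfrac16\varpi_1*(2\varpi_0+\varpi_1)*(\varpi_0+\varpi_1)-g+O(g'),
\end{equation}
where
\[
g=\varpi_0*\varpi+\tfrac16\varpi_0*\varpi_0*\varpi,\qquad
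g'(\fn)=\#\{\fp:\fp^2\mid\fn,\ N\fp\ge X^{1-3\epsilon}\}.
\]
Indeed, on squarefree ideals $S$ is the sum over $j\le3$ of the $j$-fold convolution of $\varpi_0+\varpi_1$ divided by $j!$, and \eqref{eqn:identity} is a rearrangement of this.

\begin{prop}\label{prop:sieve}
We have
\begin{gather*}
\sum_\fn b(\fn)\varpi(\fn)=(\fS W_0+o(1))\frac{X^2}{3\cL},\\
\Big|\sum_\fn a(\fn)g(\fn)\Big|+\Big|\sum_\fn b(\fn)g(\fn)\Big|+\sum_\fn(a+|b|)(\fn)g'(\fn)\ll\epsilon\frac{X^2}{\cL}.
\end{gather*}
The implied constant does not depend on $\epsilon$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We sum \eqref{eqn:identity} against $a-b$. Proposition \ref{prop:II} applies to the two terms containing $\varpi_1$.

For $S$ we use Harman's argument \cite[Chapter 3]{Har}. List the prime ideals of norm below $X^{1-3\epsilon}$ as $\fp_1,\dots,\fp_J$. Then $S(\fn)=\sum\mu(\fe)$, where $\fe$ runs over the common divisors of $\fn$ and $\fp_1\cdots\fp_J$. Proposition \ref{prop:I} covers the terms with $N\fe\le X^{1+\epsilon}$.

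In the other terms, multiply together the prime factors of $\fe$, in order of their indices, until the norm first exceeds $X^{1+\epsilon}$. This gives a factorization $\fe=\fb\fe'$ with $X^{1+\epsilon}<N\fb<X^{2-2\epsilon}$. The only condition linking $\fb$ and $\fe'$ is $i<j$, where $i$ is the largest index in $\fb$ and $j$ is the smallest index in $\fe'$. Here $j=J+1$ if $\fe'=(1)$. We remove this condition by writing
\[
\one_{i<j}=\int_0^1e((j-i)\theta)\sum_{n=1}^Je(-n\theta)\,d\theta ,
\]
at the cost of a factor $O(\cL)$. For each $\theta$ we are left with a sum as in Proposition \ref{prop:II}, with $\fa=\fn\fb^{-1}$. Hence $\sum(a-b)S\ll X^2\cL^{-2}$.

We now apply Proposition \ref{prop:sieve} and let $\epsilon\to0$, obtaining
\[
\sum_\fn a(\fn)\varpi(\fn)=(\fS W_0+o(1))\frac{X^2}{3\cL}.
\]
Prime ideals of degree greater than one contribute $O(X^{3/2})$. So this counts the pairs $(x,y)$ with $|F(x,y)|$ prime, weighted by $W(x/X,y/X)$.

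It remains to remove the weight. Consider the parts of $[0,X]^2$ within $\sigma X$ of the lines $N(x\omega_1+y\omega_2)=0$, for fixed $\sigma>0$. There are $O(X^{21/20})$ points of the square with $|F|\le X^{1/20}$. So by Lemma \ref{lem:sieve} below, these strips contain $O(\sigma X^2/\cL)$ points with $|F|$ prime. Away from the strips we approximate the square from above and below by admissible functions $W$. We then let $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\vartheta,\vartheta'$ be the roots of $t^2-yt+x$. If $f$ has leading coefficient $f_3$ and a root $\omega$, then
\[
F(x,y):=f(\vartheta)f(\vartheta')=f_3^2N(\omega^2-y\omega+x).
\]
This polynomial lies in $\Z[x,y]$, is irreducible over $\Q$, and defines a triangle. If $p$ divided all its values, then $f$ would vanish at each of the $p^2\ge4$ elements of $\mathbb F_{p^2}$. This is impossible, as $f$ is a primitive cubic. Thus Theorem \ref{thm:1} applies with $\fS>0$. Finally, $y^2-4x$ is negative or a square for only $O(X^{3/2})$ of the pairs $1\le x,y\le X$.
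\end{proof}

We prove Proposition \ref{prop:I} in \S\ref{sec:I} and Proposition \ref{prop:sieve} in \S\ref{sec:sieve}. Proposition \ref{prop:II} occupies the remaining sections.

\section{The Type I estimate}\label{sec:I}

For a finitely supported function $\kappa:\Z\to\R$, define
\[
\kappa(r;D)=\sum_{k\equiv r\bmod D}\kappa(k),\qquad
\nu_D(\kappa)=\sum_{r\bmod D}(r,D)\,|\kappa(r;D)|,\qquad
\nu(\kappa)^2=\sum_{D\ge1}\frac{\nu_D(\kappa)^2}{D^2}.
\]

\begin{lem}\label{lem:kappa}
Let $X^{2/5}\le Y\le X$. Then $\nu_D(\kappa_Y)\ll X^{-10}$ for $D\le Q$, and $\nu_D(\kappa_Y)\ll D^{1/10}$ for all $D$. In particular $\nu(\kappa_Y)\ll Q^{-2/5}$.
\end{lem}

\begin{proof}
For $D\le X^{1/3}$, Poisson summation gives
\[
m_Y(r;D)=\frac1D\sum_{q\mid D,\ q\le Q}c_q(r-h)+O(X^{-20}).
\]
If $D\le Q$, the main term is $\one_{r\equiv h\bmod D}$, which proves the first claim. In general $|c_q(r-h)|\le(r-h,D)$ for $q\mid D$, and
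\[
\frac1D\sum_{r\bmod D}(r,D)(r-h,D)\le\sum_{\substack{d,d'\mid D\\ (d,d')\mid h}}\frac{dd'}{[d,d']}\le h\Big(\sum_{d\mid D}1\Big)^2 .
\]
This gives the second claim for $D\le X^{1/3}$. For larger $D$, \eqref{eqn:mtrivial} gives
\[
\nu_D(\kappa_Y)\ll1+\frac{Q^2}Y\sum_{1\le k\le2Y}(k,D)\ll Q^2\sum_{d\mid D}1\ll D^{1/10}.\qedhere
\]
\end{proof}

For an integral ideal $\fa$, define the positive integer $n(\fa)$ by $\ell(L\cap\fa\fd)=n(\fa)\Z$. Let $I(\fa)$ be the index in $\Z^2$ of the lattice
\[
\Lambda(\fa)=\{(x,y)\in\Z^2:x\omega_1+y\omega_2\in\fa\fd\}.
\]
The elements $\xi\in L\cap\fa\fd$ with $\ell(\xi)=k$ correspond to a coset of $\Lambda(\fa)$ if $n(\fa)\mid k$. Otherwise there are none.

\begin{lem}\label{lem:lattice}
There is a fixed positive integer $M$ such that the following hold.
\begin{enumerate}
\item[(i)] We have $I(\fa)\mid N\fa$ and $n(\fa)I(\fa)\asymp N\fa$. The nonzero vectors of $\Lambda(\fa)$ have length $\gg N\fa^{1/3}$.
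\item[(ii)] If $\ell(h\fa\fd)\subset n\Z$, then $n\mid M\fa$. In particular $n(\fa)\mid M\fa$.
\item[(iii)] For $1\le k\le2H$ and $N\fa\ll X^3$,
\[
\sum_{\fa\mid\fn}a_k(\fn)=\one_{n(\fa)\mid k}\frac{W_0X^2}{I(\fa)}+O(XN\fa^{-1/3}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The index $[L:L\cap\fa\fd]$ equals $I(\fa)n(\fa)/h$. It divides $N\fa$ and is at least $N\fa/h$. Also, a nonzero element of $\fa\fd$ has norm at least $N\fa$ in absolute value. This proves (i).

The set $\mathfrak v=\{\xi\in K:\ell(\xi\mathcal O_K)\subset\Z\}$ is a fixed fractional ideal. The hypothesis of (ii) says that $h\fa\fd\subset n\mathfrak v$, so it suffices to choose $M$ with $M\mathfrak v\subset h\fd$.

Finally, recall that a coset of a plane lattice with first minimum $\lambda$ has
\begin{equation}\label{eqn:count}
\frac{\operatorname{area}(\mathcal R)}{\det}+O(1+X/\lambda)
\end{equation}
points in a convex set $\mathcal R$ of diameter $O(X)$. Partial summation gives (iii).
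\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:I}]
We have $a-b=\sum_k\kappa_H(k)a_k$. By Lemma \ref{lem:lattice}, the sum in question is
\[
\ll X^2\sum_{N\fa\le X^{5/4}}\frac{n(\fa)\,|\kappa_H(0;n(\fa))|}{N\fa}+Q^2X^{11/6}
\ll X^2\cL\sum_{n\ge1}\frac{\nu_n(\kappa_H)}{n^3}+Q^2X^{11/6}.
\]
In the second step we wrote $M\fa=n(\fa)\fa'$ and summed over $\fa'$. By Lemma \ref{lem:kappa} this is $O(X^2\cL/Q)$.
\end{proof}

We also record a bound for divisor sums.

\begin{lem}\label{lem:divisor}
There is an absolute constant $C_1$ such that $\sum_\fn a_k(\fn)\tau(\fn)^{33}\ll X^2\cL^{C_1}$, uniformly for $1\le k\le2H$.
\end{lem}

\begin{proof}
An ideal $\fn$ has at most two prime factors of norm above $N\fn^{1/3}$. The other prime factors can be grouped into at most five ideals of norm at most $N\fn^{1/3}$. So $\tau(\fn)\ll\tau(\fa)^5$ for some $\fa\mid\fn$ with $N\fa\le N\fn^{1/3}$ (compare \cite[\S4]{HB}). By Lemma \ref{lem:lattice} the sum is
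\[
\ll\sum_{N\fa\ll X}\tau(\fa)^{165}\Big(\frac{X^2n(\fa)}{N\fa}+\frac X{N\fa^{1/3}}\Big).
\]
The result follows on writing $M\fa=n(\fa)\fa'$ again.
\end{proof}

\section{Sieve bounds and the main term}\label{sec:sieve}

Here we prove Proposition \ref{prop:sieve}.

\subsection{Bounds for $\A$}

\begin{lem}\label{lem:sieve}
Let $\mathcal R\subset\R^2$ be convex with diameter $O(X)$. Let $\fm$ be either $(1)$ or a prime ideal counted by $\varpi_0$. The number of $(x,y)\in\mathcal R\cap\Z^2$ such that $\omega_0+x\omega_1+y\omega_2\in\fm\fd$ and $F(x,y)$ has no prime factor below $X^{1/20}$ is
\[
\ll\frac{\operatorname{area}(\mathcal R)}{N\fm\,\cL}+X^{5/4}N\fm^{-1/3},
\]
uniformly in $\epsilon$.
\end{lem}

\begin{proof}
We may assume that $F$ has no fixed prime divisor and that $n(\fm)\mid h$. Then $I(\fm)\asymp N\fm$, and $I(\fm)$ has no prime factor below $X^{1/20}$. Let $d$ be a squarefree product of primes below $X^{1/20}$. The points with $d\mid F(x,y)$ form $\rho(d)=\prod_{p\mid d}\rho(p)$ cosets of $d\Lambda(\fm)$. By \eqref{eqn:count}, their number is
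\[
\frac{\rho(d)\operatorname{area}(\mathcal R)}{d^2I(\fm)}+O(\rho(d)XN\fm^{-1/3}).
\]
By \eqref{eqn:rho}, Selberg's upper bound sieve of level $X^{1/10}$ (see \cite[Chapter 7]{FIO}) gives the result.
\end{proof}

On the support of $a$ we have $g(\fn)\ll S(\fn)\sum_{\fp\mid\fn}\varpi_0(\fp)$. Moreover
\begin{equation}\label{eqn:mertens}
\sum_\fp\varpi_0(\fp)/N\fp\ll\epsilon .
\end{equation}
Lemma \ref{lem:sieve} therefore gives $\sum ag\ll\epsilon X^2/\cL+X^{23/12+\epsilon}$, as required.

The spacing in Lemma \ref{lem:lattice}(i) shows that $\sum_{\fp^2\mid\fn}a_k(\fn)\ll X^2N\fp^{-4/3}$. Hence $\sum(a+|b|)g'\ll Q^2X^{5/3+\epsilon}$.

\subsection{Computation for $\B$}

Let $\gamma_K$ be the residue of $\zeta_K(s)$ at $s=1$. For a fractional ideal $\fc$, let $\operatorname{vol}_\fc$ be the Lebesgue measure on $K\otimes\R$ for which $\fc$ has covolume one. Call a class in $\fc/q\fc$ \emph{reduced} if it generates this $\mathcal O_K$-module. We need the prime number theorem of Mitsui \cite{Mi} in the following form; see also Kai \cite{Ka}.

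\begin{lem}\label{lem:mitsui}
Fix $\fc$ and $C>0$. Let $\mathcal C$ be a cube in a ball of radius $O(Y)$ about the origin, let $q\le(\log Y)^C$, and fix a reduced class in $\fc/q\fc$. Then
\[
\sum_\pi\log N(\pi\fc^{-1})=\frac{\operatorname{vol}_\fc(\mathcal C)}{\gamma_K\phi_K(q)}+O\big(Y^3(\log Y)^{-C}\big),
\]
where $\pi$ runs over the elements of that class in $\mathcal C$ for which $\pi\fc^{-1}$ is prime. The implied constant is ineffective.
\end{lem}

\begin{lem}\label{lem:model}
Suppose that $N\fm\le X^{5/2}$ and that $\fm$ has no prime factor of norm below $X^{1/2}$. Then, uniformly in $\fm$,
\[
\sum_\fp b(\fm\fp)=(\fS W_0+o(1))\frac{X^2}{N\fm\log(X^3/N\fm)}.
\]
\end{lem}

\begin{proof}
The sequence $\B$ gives $\xi\in\fd$ the weight $b_\infty(\xi)\sum_{q\le Q}r_q(\xi)$, where
\[
b_\infty(\xi)=W\Big(\frac xX,\frac yX\Big)\frac1H\psi\Big(\frac{hz}H\Big),\qquad r_q(\xi)=\one_L(\xi)\,c_q(\ell(\xi)-h).
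\]
We have $\int b_\infty\,d\operatorname{vol}_\fd=W_0X^2$. Let $\sigma_q$ be the mean of $r_q$ over the reduced classes in $\fd/hq\fd$. This mean is unchanged if $hq$ is replaced by a multiple.

Choose $\fc$ from a fixed set of ideal class representatives so that $\fm\fc=(\alpha)$, where all conjugates of $\alpha$ have size $\asymp N\fm^{1/3}$. The elements to be counted are $\xi=\alpha\pi$, with $\pi\in\fc':=\fd\fc^{-1}$ and $\pi\fc'^{-1}$ prime. Multiplication by $\alpha$ is an isomorphism from $\fc'/hq\fc'$ to $\fd/hq\fd$.

Put $Y=XN\fm^{-1/3}\ge X^{1/6}$. The weight $b_\infty(\alpha\pi)/\log N(\pi\fc'^{-1})$ is smooth at scale $YQ^{-12}$. We cut its support into cubes of side $Y\cL^{-C}$, with $C$ large, and apply Lemma \ref{lem:mitsui} with a still larger exponent. This gives
\[
\sum_\fp b(\fm\fp)=\frac{\sum_{q\le Q}\sigma_q}{\gamma_KN\fm}\int\frac{b_\infty(\xi)\,d\operatorname{vol}_\fd(\xi)}{\log(|N\xi|/N(\fm\fd))}+O\Big(\frac{X^2}{N\fm\,\cL^2}\Big).
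\]
So it suffices to prove that $\sum_q\sigma_q$ converges to $\gamma_K\fS$.

The function $\one_L$ is an average of additive characters of $\fd/h\fd$. Let $\chi$ be the product of one of these with $e(j\ell/q)$, where $(j,q)=1$. The mean of $\chi$ over reduced classes is the normalized Ramanujan sum $\mu(\ff)/\phi_K(\ff)$, where $\ff$ is the largest integral ideal such that $\chi$ is trivial on $\ff\fd$. Since $\ell(h\ff\fd)\subset q\Z$, Lemma \ref{lem:lattice}(ii) gives $N\ff\gg q^3$. Hence $\sigma_q\ll q^{-3/2}$, and the series converges absolutely.

We may therefore sum over $q\mid h\cdot n!$ and let $n\to\infty$. The sum of $r_q(\xi)$ over these $q$ is $h\cdot n!$ if $\xi\in L$ and $z\equiv1\bmod n!$, and is zero otherwise. Thus for $n\ge h$,
\[
\sum_{q\mid h\cdot n!}\sigma_q=\prod_{p\le n}\bigg\{\Big(1-\frac{\rho(p)}{p^2}\Big)\prod_{\fp\mid p}\Big(1-\frac1{N\fp}\Big)^{-1}\bigg\}.
\]
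This tends to $\gamma_K\fS$, by Mertens' theorem for $\Q$ and for $K$.
\end{proof}

The case $\fm=(1)$ is the first assertion of Proposition \ref{prop:sieve}. Now take $\fm$ to be a product of one or two primes counted by $\varpi_0$. By \eqref{eqn:mertens} we get $\sum bg\ll\epsilon X^2/\cL$. This completes the proof of Proposition \ref{prop:sieve}.

\section{Proposition \ref{prop:II}: reduction to vectors}\label{sec:initial}

We deduce Proposition \ref{prop:II} from the following estimate, which no longer involves $K$.

\begin{prop}\label{prop:vectors}
Suppose that $AB\asymp X$ and $A,B\ge X^{1/3+\epsilon}$. Let $u,v:\Z^3\to\mathbb C$ be bounded by $1$ and supported on $|\alpha|\asymp A$ and $|\beta|\asymp B$ respectively. Then
\[
\sum_{\alpha,\beta}u(\alpha)v(\beta)\kappa_H(\alpha\cdot\beta)\ll X^2Q^{-2/5}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:II}]
First discard the terms in which $\tau(\fa)$ or $\tau(\fb)$ exceeds $Q^{1/10}$. By \eqref{eqn:mtrivial} and Lemma \ref{lem:divisor}, they contribute
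\[
\ll\sum_k|\kappa_H(k)|\sum_\fn a_k(\fn)\tau(\fn)^3\big(\tau(\fn)Q^{-1/10}\big)^{30}\ll X^2\cL^{C_1}Q^{-1}.
\]
We may now assume that $u,v\ll Q^{1/10}$.

Split the sum into $O(\cL)$ parts, according to the ideal class of $\fb$ and a dyadic range $N\fb\asymp B^3$. In each part there is a fixed ideal $\fc$ such that $\fb\fc$ is principal. For each $\fb$ choose one generator $\beta$ of $\fb\fc$ with all conjugates of size $\asymp B$. The elements $\xi$ with $\fb\mid\xi\fd^{-1}$ are then $\xi=\alpha\beta$ with $\alpha\in\fd\fc^{-1}$. In the terms that contribute, all conjugates of $\alpha$ have size $\asymp A:=X/B$.

The condition $\alpha\beta\in L$ disappears when we split $\alpha$ and $\beta$ into classes modulo $h\fd\fc^{-1}$ and $h\fc$. The weight $W$ is a fixed smooth function of $(\alpha/A,\beta/B)$, which ranges over a bounded set. So Fourier inversion separates the variables at bounded cost.

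Finally, fix a $\Z$-basis $\gamma_1,\gamma_2,\gamma_3$ of $\fc$. Identify $\beta$ with its vector of coordinates, and $\alpha$ with $(\ell(\alpha\gamma_i))_i\in\Z^3$. Both maps are linear and injective, and $\ell(\alpha\beta)$ becomes $\alpha\cdot\beta$. By Proposition \ref{prop:vectors}, with $\epsilon/4$ in place of $\epsilon$, the remaining terms contribute $O(X^2\cL Q^{-1/5})$. It suffices to take $C_0=C_1+20$.
\end{proof}

\section{Sketch of the proof of Proposition \ref{prop:vectors}}

This section is only a guide to the three that follow. Suppose that $B\le A$. A typical $\alpha$ satisfies $\alpha\cdot\beta=h$ for about $B^2/A$ vectors $\beta$, so this is the most that can be saved after Cauchy--Schwarz in $\alpha$. On the other hand, a pair $\beta,\beta'$ has a common solution $\alpha$ with probability about $A/B^2$. To detect this event we need about $B^2/A$ harmonics, and we must save that factor in the resulting exponential sums. When $A=B$ it is as large as $X^{1/2}$.

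We therefore confine $\beta$ to a cone of aperture $\delta=RA/B^2$ before applying Cauchy--Schwarz, where $R$ is a tiny power of $X$. This shortens $\beta\times\beta'$ by the factor $\delta$, and both occurrences of $B^2/A$ above become $R$. (Sums over such nearly parallel pairs were analysed by Li \cite{Li} for $h=0$, where they arise when one variable in $x^3+2y^3$ is small.) Since $h$ is small, the relevant $\alpha$ lie near the plane perpendicular to the cone. In a reduced basis the two regions become boxes, with sides roughly $T$ for $\beta$ and $T^2$ for $\alpha$, where $T^3=A^2/B$.

In these coordinates, fix the last two entries of $\beta$ and of $\beta'$. The harmonics are Kloosterman fractions to the modulus $q=|\beta_2\beta_3'-\beta_3\beta_2'|$, which has size about $T^2$. Such fractions also govern the determinant equation in the work of Duke, Friedlander and Iwaniec \cite{DFI}. Each of the free variables $\beta_1,\beta_1'$ has length only about $\sqrt q$. Together, however, they cover essentially all residues modulo $q$. So two more applications of Cauchy--Schwarz produce sums which are almost complete.

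This argument replaces the condition $\alpha\cdot\beta=h$ by the weight $m_Y(\alpha\cdot\beta)$ with $Y=T^{5/2}$. The large sieve then lets us increase $Y$ to $H$.

\section{Proof of Proposition \ref{prop:vectors}: reduction to narrow cones}

By symmetry we may assume that $B\le A$. Put
\[
T=(A^2/B)^{1/3},\qquad Y=T^{5/2}.
\]
Then $X^{1/6}\ll T\ll X^{1/3}$ and $X^{5/12}\ll Y\ll X^{5/6}$.

\subsection{Shortening the model}

\begin{lem}\label{lem:largesieve}
We have $\sum_{\alpha,\beta}u(\alpha)v(\beta)(m_Y-m_H)(\alpha\cdot\beta)\ll X^2/Q$.
\end{lem}

\begin{proof}
Let $\Sigma(\theta)=\sum u(\alpha)v(\beta)e(\theta\,\alpha\cdot\beta)$. By Fourier inversion, the sum is at most
\[
\sum_{q\le Q}\sum_{j\bmod q}\int_\R|\hat\psi(Y\theta)-\hat\psi(H\theta)|\,|\Sigma(j/q+\theta)|\,d\theta .
\]
Consider the matrix $(e(\theta mn))$, with $|m|\ll A$ and $|n|\ll B$. The square of its operator norm is
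\[
\ll(1+A|\theta|)(B+|\theta|^{-1})\ll|\theta|^{-1}+A+X|\theta| .
\]
For $|\theta|\le1/2$, this follows from the large sieve applied to blocks of $m$ of length $1/(2|\theta|)$. Otherwise it is trivial. We take the third tensor power of this matrix and split $\alpha$ into classes modulo $q$, obtaining
\[
\Sigma(j/q+\theta)\ll q^3X^{3/2}\big(|\theta|^{-1}+A+X|\theta|\big)^{3/2}.
\]
Also $\hat\psi(Y\theta)-\hat\psi(H\theta)\ll\min\{H|\theta|,(1+Y|\theta|)^{-10}\}$. The total is therefore
\[
\ll Q^5X^{3/2}\big(H^{1/2}+A^{3/2}Y^{-1}+X^{3/2}Y^{-5/2}\big).
\]
The three terms in parentheses are $O(X^{1/2}Q^{-6})$, $O(X^{1/3})$ and $O(X^{11/24})$.
\end{proof}

It now suffices to prove Proposition \ref{prop:vectors} with $\kappa_Y$ in place of $\kappa_H$.

\subsection{Cones}

We shall use the following estimate in each cone.

\begin{prop}\label{prop:box}
There is an absolute constant $\eta_0>0$ with the following property. Fix $0<\eta\le\eta_0$, let $T$ be large, and put $R=T^\eta$. Suppose that
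\[
TR^{-3}\le B_1,B_2,B_3\le TR^3,\qquad V=B_1B_2B_3,\qquad Z\asymp V/R .
\]
Write $\tilde\alpha=(\alpha_iB_i/Z)_i$ and $\tilde\beta=(\beta_i/B_i)_i$. Let $u,v:\Z^3\to\mathbb C$ be bounded by $1$, with $u$ supported on $|\tilde\alpha|\ll1$ and $v$ supported on primitive vectors with $|\tilde\beta|\asymp1$. Let $\kappa:\Z\to\R$ be supported on $1\le k\le2T^{5/2}$, and suppose that
\begin{equation}\label{eqn:kappahyp}
|\kappa(k)|\le\one_{k=h_0}+RT^{-5/2}
\end{equation}
for some positive integer $h_0\ll1$. Then
\[
\sum_{\alpha,\beta}u(\alpha)v(\beta)\kappa(\alpha\cdot\beta)\ll Z^2\big(\nu(\kappa)+(1+\|\kappa\|_1)R^{-1/2}\big).
\]
\end{prop}

We now deduce Proposition \ref{prop:vectors}. Take $\eta=\min(\eta_0,\epsilon)$ and $R=T^\eta$.

If $\beta$ is primitive, the lattice of integer vectors perpendicular to $\beta$ has determinant $|\beta|$ and contains two independent vectors of length at most $|\beta|$. So for primitive $\beta$ with $|\beta|\ll A$ we have
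\begin{equation}\label{eqn:degree}
\#\{|\alpha|\ll A:\alpha\cdot\beta=k\}\ll A^2/|\beta| .
\end{equation}

Replace $\beta$ by $d\beta$ with $\beta$ primitive, so that $|\beta|\asymp B_0:=B/d$. By \eqref{eqn:degree}, each $d$ contributes $O(Q^2X^2/d^2)$. We may therefore discard $d>Q^3$. For the other $d$, put $\kappa(k)=\kappa_Y(dk)$. This function satisfies the hypotheses of Proposition \ref{prop:box}. Also $\nu_D(\kappa)\le\nu_{dD}(\kappa_Y)/d$, so Lemma \ref{lem:kappa} gives
\[
\nu(\kappa)\le\nu(\kappa_Y)\ll Q^{-2/5}.
\]
We will show that each $d\le Q^3$ contributes $O((AB_0)^2Q^{-2/5})$. Summing over $d$ then finishes the proof.

After splitting the sum into three parts and permuting coordinates, we may assume that $|\beta_3|\ge|\beta_1|,|\beta_2|$. Set
\[
\delta=RA/B_0^2,\qquad Z=\delta AB_0=dRT^3 .
\]
Then $1/B_0\le\delta\le1$, since $A/B^2\ll X^{-3\epsilon}$. Moreover $\delta^2B_0^3=RZ$.

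For $\mathbf y\in[-2,2]^2$, let $\Sigma_{\mathbf y}$ be the part of our sum in which
\[
|\beta_1/\beta_3-y_1|\le\delta,\qquad|\beta_2/\beta_3-y_2|\le\delta .
\]
The whole sum is $(2\delta)^{-2}\int\Sigma_{\mathbf y}\,d\mathbf y$, and $\delta^{-2}Z^2=(AB_0)^2$. So it suffices to prove that
\begin{equation}\label{eqn:conegoal}
\int|\Sigma_{\mathbf y}|\,d\mathbf y\ll Z^2Q^{-2/5}.
\end{equation}
There are $O(\delta^2B_0^3)$ vectors $\beta$ in $\Sigma_{\mathbf y}$, so \eqref{eqn:degree} gives the trivial bound $\Sigma_{\mathbf y}\ll Q^2Z^2$.

Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of $\Z^3$ for the norm
\[
\|\gamma\|_{\mathbf y}=\max\Big\{\frac{|\gamma_1-y_1\gamma_3|}{\delta B_0},\frac{|\gamma_2-y_2\gamma_3|}{\delta B_0},\frac{|\gamma_3|}{B_0}\Big\}.
\]
First suppose that $\lambda_1<\lambda:=1/(R^2T)$. We have $\delta B_0\le(RZ)^{1/3}<1/\lambda$, so a nonzero integer vector with $\|\gamma\|_{\mathbf y}<\lambda$ has $1\le|\gamma_3|\le\lambda B_0$. Each value of $\gamma_3$ occurs for a set of $\mathbf y$ of measure $O((\lambda\delta B_0)^2)$. These $\mathbf y$ therefore have total measure $O(\lambda^3RZ)=O(R^{-3})$, and the trivial bound suffices for them.

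Now suppose that $\lambda_1\ge1/(R^2T)$, and put $B_i=1/\lambda_i$. By Minkowski's second theorem, $V=B_1B_2B_3\asymp RZ$. It follows that $TR^{-3}\le B_i\le TR^3$. By reduction theory (see \cite[Chapters V and VIII]{Ca}), there is a basis $\mathbf e_1,\mathbf e_2,\mathbf e_3$ of $\Z^3$ such that
\[
\Big\|\sum_in_i\mathbf e_i\Big\|_{\mathbf y}\asymp\max_i|n_i|/B_i .
\]
Every $\beta$ in $\Sigma_{\mathbf y}$ has $\|\beta\|_{\mathbf y}\asymp1$. Next, for any $\gamma$ and $|\alpha|\ll A$,
\[
\alpha\cdot\gamma=\gamma_3(\alpha_1y_1+\alpha_2y_2+\alpha_3)+O(Z\|\gamma\|_{\mathbf y}).
\]
If $\alpha$ contributes to $\Sigma_{\mathbf y}$, then $|\alpha\cdot\beta|\le2Y\le Z$ for some $\beta$ in the cone. Taking $\gamma=\beta$ shows that $\alpha_1y_1+\alpha_2y_2+\alpha_3\ll Z/B_0$. Taking $\gamma=\mathbf e_i$ then shows that $\alpha\cdot\mathbf e_i\ll Z/B_i$.

We now write $\beta$ in the basis $(\mathbf e_i)$ and $\alpha$ in the dual basis. This preserves primitivity and the dot product. Proposition \ref{prop:box} applies and gives $\Sigma_{\mathbf y}\ll Z^2Q^{-2/5}$. This proves \eqref{eqn:conegoal}.

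\section{Proof of Proposition \ref{prop:box}}

From now on, $U\lessapprox U'$ means that $U\ll R^CU'$ for some absolute constant $C$. This notation absorbs logarithms and divisor functions of integers of size $T^{O(1)}$. We have $\|\kappa\|_1\lessapprox1$, and $T\lessapprox|\beta|\lessapprox T$ on the support of $v$. Put
\[
P=T^{1/100}.
\]

Let $\Sigma$ be the sum to be estimated, and let $\Phi(\alpha)=\exp(-\pi|\tilde\alpha|^2)$. By Cauchy--Schwarz,
\begin{equation}\label{eqn:CS}
|\Sigma|^2\ll\frac{Z^3}V\sum_{\beta,\beta'}v(\beta)\overline{v(\beta')}\sum_{k,k'}\kappa(k)\kappa(k')\cN,
\qquad
\cN=\sum_{\substack{\alpha\cdot\beta=k\\ \alpha\cdot\beta'=k'}}\Phi(\alpha).
\end{equation}
Since $V/Z\asymp R$, it suffices to show that the sum over $\beta,\beta',k,k'$ is
\begin{equation}\label{eqn:goal}
\ll ZV\nu(\kappa)^2+Z^2(1+\|\kappa\|_1^2).
\end{equation}
A contribution which is $\lessapprox T^6P^{-1/2}$ is $O(Z^2)$ if $\eta_0$ is small enough. We call such contributions \emph{negligible}.

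\subsection{The diagonal}

Suppose that $\beta$ and $\beta'$ are parallel, so that $\beta'=\pm\beta$. In the coordinates $\tilde\alpha$, the integer vectors perpendicular to $\beta$ form a lattice of determinant $V|\tilde\beta|/Z^2$. This lattice contains two independent vectors of length $\lessapprox1/T$. Hence $\cN\ll Z^2/V$, and these terms contribute $O(Z^2\|\kappa\|_1^2)$.

\subsection{Counting points on a line}

For the other pairs, write
\[
w=\beta\times\beta'=Dw_0,\qquad s=|\tilde\beta\times\tilde\beta'|,\qquad t=Vs/Z,
\]
with $D\ge1$ and $w_0$ primitive. Then $t\ll R$, and both $s$ and $t$ agree with $|w|/T^2$ up to a factor $R^{O(1)}$.

Extend $\beta$ to a basis of $\Z^3$. We see that $\beta'\equiv\lambda\beta\bmod D$ for a unique unit $\lambda$ modulo $D$. The equations in \eqref{eqn:CS} have an integer solution exactly when $k'\equiv\lambda k\bmod D$, and the solutions then form a coset of $\Z w_0$.

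The real solutions form a line parallel to $w$. Let $\alpha^*$ be the point on it with $|\tilde\alpha^*|$ minimal. Since $\alpha\cdot\beta=Z\tilde\alpha\cdot\tilde\beta$, we have
\begin{equation}\label{eqn:star}
|\tilde\alpha^*|=\frac{|k'\tilde\beta-k\tilde\beta'|}{Zs}\lessapprox\frac{T^{-1/2}}s,
\qquad
\Phi(\alpha^*+\theta w)=\Phi(\alpha^*)e^{-\pi t^2\theta^2}.
\end{equation}
Comparing the sum along the line with the integral, we get
\begin{equation}\label{eqn:NE}
\cN=\cN_0+E,\qquad\cN_0=\one_{k'\equiv\lambda k\bmod D}\,\Phi(\alpha^*)\frac Dt,\qquad E\ll1 .
\end{equation}
In the next section we prove the following Lemma, which shows that $E$ makes a negligible contribution.

\begin{lem}\label{lem:error}
For all $1\le k,k'\le2T^{5/2}$ we have $\sum_{\beta'\ne\pm\beta}v(\beta)\overline{v(\beta')}E\lessapprox T^6/P$.
\end{lem}

It remains to treat $\cN_0$. Call a pair $\beta,\beta'$ \emph{generic} if $D\le P$ and $s\ge1/P$.

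\subsection{Generic pairs}

By \eqref{eqn:star}, replacing $\Phi(\alpha^*)$ by $1$ costs $\lessapprox T^5P^4$ in total, which is negligible. The sum over $k,k'$ then equals $(D/t)\,\Xi_D(\lambda)$, where
\[
\Xi_D(\lambda)=\sum_{r\bmod D}\kappa(r;D)\kappa(\lambda r;D).
\]
For a given $r$, the map $\lambda\mapsto\lambda r$ modulo $D$ is at most $(r,D)$ to one. Hence $\sum_\lambda|\Xi_D(\lambda)|\le\nu_D(\kappa)^2$.

Fix $D$ and $\lambda$. Around each of the corresponding points $(\tilde\beta,\tilde\beta')\in\R^6$, place a box with sides $1/B_i$ in the first three coordinates and $D/B_i$ in the last three. These boxes do not overlap, and each has volume $D^3/V^2$. Their diameter is $\lessapprox P/T$, so $s$ varies by at most a bounded factor on each. The function $1/|\mathbf x\times\mathbf x'|$ is locally integrable on $\R^6$. So the sum of $1/s$ over these pairs is $O(V^2/D^3)$. The generic pairs therefore contribute
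\[
\ll\sum_{D\le P}\frac{DZ}V\,\nu_D(\kappa)^2\,\frac{V^2}{D^3}\le ZV\nu(\kappa)^2 .
\]

\subsection{The remaining pairs}

These pairs have $|w_0|\lessapprox T^2/P$. Note that $D\le T^{5/2}$, and that $h_0\equiv\lambda h_0\bmod D$ implies $D\mid h_0(\beta'-\beta)$. So \eqref{eqn:kappahyp} gives
\begin{equation}\label{eqn:exceptional}
\sum_{k,k'}|\kappa(k)\kappa(k')|\,\cN_0\lessapprox\frac{T^2}{|w_0|}\Big(\frac1D+\one_{D\mid h_0(\beta'-\beta)}\Big).
\end{equation}

Suppose that a given $w$ occurs. The lattice perpendicular to $w_0$ has determinant $|w_0|$ and contains two independent vectors of length $\lessapprox T$. So there are $\lessapprox T^2/|w_0|$ choices for $\beta$. Then $\beta'$ is determined modulo $\Z\beta$, which leaves $\lessapprox1$ choices. The first term in \eqref{eqn:exceptional} therefore contributes
\[
\lessapprox\sum_{D\lessapprox T^2}\frac1D\sum_{0<|w_0|\lessapprox T^2/P}\frac{T^4}{|w_0|^2}\lessapprox\frac{T^6}P .
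\]
The same calculation shows that the second term contributes $\lessapprox T^6P^{-1/2}$ in the range $D\le P^{1/2}$.

For $D>P^{1/2}$, put $\gamma=h_0(\beta'-\beta)/D\in\Z^3$. Then $0<|\gamma|\lessapprox TP^{-1/2}$ and $\beta\times\gamma=h_0w_0$. The pair is determined by $\beta$, $\gamma$ and $D$, and given $\gamma$ there are $\lessapprox T/|\gamma|$ choices for $D$. For $r\ge1$, there are $\lessapprox Tr^2$ vectors $\beta$ within distance $r$ of $\R\gamma$. Hence
\[
\sum_{\beta\notin\R\gamma}\frac1{|\beta\times\gamma|}\lessapprox T+\frac{T^2}{|\gamma|}\lessapprox\frac{T^2}{|\gamma|}.
\]
This range therefore contributes $\lessapprox\sum_\gamma T^5/|\gamma|^2\lessapprox T^6P^{-1/2}$.

All of these contributions are negligible. This proves \eqref{eqn:goal}, subject to Lemma \ref{lem:error}.

\section{Proof of Lemma \ref{lem:error}}

We fix the quadruple $(\beta_2,\beta_2',\beta_3,\beta_3')$ and sum over $x=\beta_1$ and $x'=\beta_1'$. Put
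\[
q=|w_1|=|\beta_2\beta_3'-\beta_3\beta_2'|,\qquad m=2\beta_2\beta_2'(k\beta_2'-k'\beta_2).
\]

\subsection{Pruning}

Call the quadruple \emph{good} if $m\ne0$, $q\ge T^2/P^2$, and the part of $q$ composed of primes $p$ with $p\mid m$ or $p^2\mid q$ is at most $P^4$. We claim that there are $\lessapprox T^4/P$ other quadruples. Since $E\ll1$, these may then be discarded.

There are $\lessapprox T$ pairs $(\beta_2,\beta_2')$ with $m=0$. Summing over the greatest common divisor, we find $\lessapprox T^2/P$ further pairs with $|\beta_2|/\gcd(\beta_2,\beta_2')<T/P$.

Fix any other pair. Each value of $q$ then arises from $\lessapprox P$ pairs $(\beta_3,\beta_3')$. If the quadruple is not good, then either $q<T^2/P^2$, or $q$ has a divisor $q'q''>P^4$ with $q'\mid m$ and $q''$ squarefull. The number of such $q\lessapprox T^2$ is
\[
\lessapprox\frac{T^2}{P^2}+\sum_{q'\mid m}\frac{T^2}{q'}\Big(\frac{q'}{P^4}\Big)^{1/2}\lessapprox\frac{T^2}{P^2}.
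\]
This proves the claim. It now suffices to show that each good quadruple contributes $\lessapprox T^2/P$.

\subsection{Poisson summation}

Let $\Gamma\subset\Z^2$ be the lattice spanned by the vectors $(\beta_2,\beta_2')$ and $(\beta_3,\beta_3')$. Then $G=\Z^2/\Gamma$ has order $q$. An integer $n$ is the first coordinate of a solution $\alpha$ exactly when $n(x,x')=(k,k')$ in $G$. Define
\[
\cK_j(x,x')=\sum_{\substack{n\bmod q\\ n(x,x')=(k,k')\text{ in }G}}e\Big(\frac{jn}q\Big),
\]
which is a function on $G$. By \eqref{eqn:star} and Poisson summation in $n$,
\[
\cN=\Phi(\alpha^*)\sum_{j\in\Z}\varphi_j(t)\,e\Big(-\frac{j\alpha_1^*}q\Big)\cK_j(x,x'),\qquad\varphi_j(t)=t^{-1}e^{-\pi j^2/t^2}.
\]
The first coordinates of the solutions are spaced $q/D$ apart, so the term $j=0$ is $\cN_0$. Since $t\ll R$, the terms with $|j|>R^2$ contribute $O(T^{-10})$. We may therefore fix $j$ with $1\le|j|\le R^2$.

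Write $q=q_0q_1$, where $q_1$ is the product of the primes $p$ which divide $q$ exactly once and do not divide $jm$. Then $q_0\lessapprox P^4$. By the Chinese Remainder Theorem, $G$ is the product of a group of order $q_0$ and of groups of order $p$ for $p\mid q_1$. The function $\cK_j$ factors accordingly, and its first factor is bounded by $q_0$.

For $p\mid q_1$, the map $(x,x')\mapsto y=\beta_2'x-\beta_2x'$ identifies the $p$-part of $G$ with $\mathbb F_p$. The images of $(k,k')$, $(1,0)$ and $(0,1)$ are all nonzero, since $p\nmid m$. So the factor of $\cK_j$ at $p$ is
\begin{equation}\label{eqn:local}
\one_{y\ne0}\,e(c\bar y/p)
\end{equation}
for some $c\not\equiv0\bmod p$, where $\bar y$ is the inverse of $y$. In particular $\cK_j\lessapprox P^4$.

Next we remove the weights. We have $s\ge q/(B_2B_3)$, so $1/s\lessapprox P^2$. Then \eqref{eqn:star} gives
\[
\Phi(\alpha^*)e(-j\alpha_1^*/q)-1\lessapprox P^4T^{-1/2}.
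\]
Cut the ranges for $x$ and $x'$ into intervals of length $U=T^{3/4}$. On a product of two such intervals, $t$ varies by $\lessapprox T^{-1/4}$. Also $\varphi_j$ and $\varphi_j'$ are bounded on $(0,\infty)$. Replacing the weights by a constant on each product therefore costs
\[
\lessapprox T^2P^4\big(P^4T^{-1/2}+T^{-1/4}\big)\ll T^2/P .
\]
Thus it suffices to prove that
\begin{equation}\label{eqn:block}
\mathcal S:=\sum_{x\in I}\sum_{x'\in I'}v_xv'_{x'}\cK_j(x,x')\lessapprox U^2/P
\end{equation}
for intervals $I,I'$ of length $U$ and coefficients bounded by $1$.

\subsection{The bilinear form}

Two applications of Cauchy--Schwarz give
\begin{equation}\label{eqn:fourth}
|\mathcal S|^4\ll U^4\sum_{|r|,|r'|\le U}\Big|\sum_{x\in I\cap(I-r)}\ \sum_{x'\in I'\cap(I'-r')}\mathcal G_{r,r'}(x,x')\Big|,
\end{equation}
where
\[
\mathcal G_{r,r'}(x,x')=\cK_j(x,x')\overline{\cK_j(x+r,x')}\,\overline{\cK_j(x,x'+r')}\cK_j(x+r,x'+r').
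\]
The terms with $rr'=0$ contribute $\lessapprox U^7P^{16}$.

For the other terms we complete the sum over $G$. The characters of $G$ are $e(\theta x+\theta'x')$, where $(\theta,\theta')$ runs over the points of the dual lattice of $\Gamma$ in $[-1/2,1/2)^2$. Since $\Gamma$ is spanned by vectors of length $\lessapprox T$, each square of side $1/T$ contains $\lessapprox1$ of these points. Hence
\[
\frac1q\sum_{(\theta,\theta')}\min(T,|\theta|^{-1})\min(T,|\theta'|^{-1})\lessapprox\frac{T^2}q\le P^2 .
\]
So the inner double sum in \eqref{eqn:fourth} is $\lessapprox P^2\max_\chi|\sum_G\mathcal G_{r,r'}\chi|$, where $\chi$ runs over the characters of $G$.

This complete sum factors. The factor belonging to $q_0$ is at most $q_0^5$. By \eqref{eqn:local}, the factor at $p\mid q_1$ is
\[
\sum_{y\ne0,\,-y_1,\,-y_2,\,-y_1-y_2}e\Big(\frac{c\big(\bar y-\overline{y+y_1}-\overline{y+y_2}+\overline{y+y_1+y_2}\big)+c'y}p\Big),
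\]
where $y_1=\beta_2'r$, $y_2=-\beta_2r'$, and $c'$ depends on $\chi$. This is always at most $p$.

Suppose that $p\nmid rr'$. Then $y_1y_2\ne0$, so the rational function in the exponent has a simple pole at $y=0$. Indeed its residue there is $c$ or $2c$, and $p$ is odd. We now use Weil's theorem \cite{We} (see also \cite{Bo}): if a rational function over $\mathbb F_p$ has bounded degree and a simple pole, then its exponential sum is $O(\sqrt p)$. It follows that
\[
\sum_G\mathcal G_{r,r'}\chi\lessapprox P^{20}\,T\,(q,rr')^{1/2}.
\]
Finally, $\sum_{0<|r|\le U}(q,r)\lessapprox U$, and so \eqref{eqn:fourth} gives
\[
|\mathcal S|^4\lessapprox U^7P^{16}+U^6P^{22}T\ll U^8P^{-28}.
\]
This proves \eqref{eqn:block} and Lemma \ref{lem:error}, and the proof of Theorem \ref{thm:1} is complete.

\end{document}
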